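\documentclass[leqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Conj}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\lio}{\boldsymbol{\lambda}}
\newcommand{\raz}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
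\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{On the pair correlation problem for small multiplicative sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-point correlations of multiplicative functions supported on a set of density zero, at the scale of the mean spacing of that set. We prove that the sums of two squares have Poissonian pair correlation. This is the two-point case of the conjecture that the distinct Laplace eigenvalues of the square torus obey Poisson statistics. The same result holds for all multiplicative sets of density zero whose primes are specified by congruence conditions and have positive density.

For the Liouville function restricted to such a set we obtain exact square-root cancellation. We deduce local Fourier uniformity over compact null sets of frequencies, with unweighted averages and in intervals of the optimal length. The main new tool is a norm estimate for matrices indexed by a sifted set, proved by localizing along multiplicative F{\o}lner sets and comparing with a random submatrix.
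\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the local behaviour of multiplicative functions on sets of integers of density zero. We write $\lio$ for the Liouville function and $e(t)=e^{2\pi it}$. The letters $p,q$ denote primes.

\subsection{Local Fourier uniformity and two-point correlations}
Tao's local Fourier uniformity conjecture \cite{Ta2} predicts that
\begin{equation}\label{FU}
\lim_{H\to\infty}\limsup_{X\to\infty}\frac1X\int_0^X\sup_{\alpha\in C}\Big|\frac1H\sum_{x<n\le x+H}\lio(n)e(\alpha n)\Big|\,dx=0
\end{equation}
for $C=\T$. See \cite{MRT,Pi2} for results in which $H$ grows with $X$. Kanigowski, Lema\'nczyk, Richter and Ter\"av\"ainen \cite{KLRT} proved the logarithmically averaged form of \eqref{FU} for every closed null set $C$. The arithmetic fact behind their theorem is that the local spectrum of $\lio$ is flat, that is, its two-point correlations vanish. This is due to Tao \cite{Ta1} for logarithmic averages, and was recently obtained for unweighted averages in \cite{OA}; see also \cite{Li}.

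Estimates with an error term $o(X)$ say nothing about a set of density zero. For such a set one should take intervals containing a bounded number of its elements, and ask again whether the spectrum is flat. Already for the constant function on the best known example, this is an old problem.

\subsection{Pair correlation of sums of two squares}
Let $\cB$ be the set of positive integers that are sums of two squares. Up to scaling, these are the distinct non-zero Laplace eigenvalues of the square torus. By Landau's theorem, the mean spacing
$$\Delta(X)=X/|\cB\cap[1,X]|$$
is asymptotic to a constant times $\sqrt{\log X}$. The following is the form that the Berry--Tabor prediction \cite{BT} takes for this torus; see \cite{CK,FKR}.

\begin{Conj}\label{conj}
Let $x$ be uniformly distributed in $[0,X]$. As $X\to\infty$, the random set $(\cB-x)/\Delta(X)$ converges in distribution to a Poisson process of intensity $1$.
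\end{Conj}

Poissonian pair correlation is known for almost all flat tori \cite{Sa} and for Diophantine rectangular tori \cite{EMM}. For the square torus, Connors and Keating \cite{CK} derived it from a conjectural formula for the number of pairs $n,n+h\in\cB$. Freiberg, Kurlberg and Rosenzweig \cite{FKR} derived all of Conjecture~\ref{conj} from a Hardy--Littlewood type hypothesis.

Unconditionally, the number of pairs $n,n+h\in\cB$ is known up to a constant factor \cite{Ho,In}. Matom\"aki and Radziwi\l{}\l{} \cite{MR2} showed that almost all intervals of length $L\Delta(X)$ contain $(1+o(1))L$ elements of $\cB$ when $L\to\infty$. Our first result treats bounded $L$.

\begin{Th}\label{th:squares}
For all real $a<b$ we have
$$\lim_{X\to\infty}\frac{1}{|\cB\cap[1,X]|}\Big|\Big\{(n,n')\in\cB^2\colon\ n,n'\le X,\ n\ne n',\ a\le\frac{n-n'}{\Delta(X)}\le b\Big\}\Big|=b-a.$$
\end{Th}

\begin{Cor}\label{c:gaps}
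Fix $L>0$.
\begin{enumerate}
\item[(i)] For $x$ uniform in $[0,X]$, both the mean and the variance of $|\cB\cap(x,x+L\Delta(X)]|$ tend to $L$.
\item[(ii)] Among the gaps between consecutive elements of $\cB\cap[1,X]$, the proportion of length at most $L\Delta(X)$ is $L+O(L^2)+o(1)$, with an absolute implied constant.
\end{enumerate}
\end{Cor}

For a fixed shift, two-point correlations have very recently been estimated with savings of a substantial power of $\log X$ \cite{Sh}. We do not know whether those methods also reach Theorem~\ref{th:squares}. Our proof is independent of them and of \cite{OA}.

\subsection{Multiplicative functions supported on small sets}
A set $\cN\subset\N$ is \emph{multiplicative} if $\raz_\cN$ is a multiplicative function. Let $f\colon\N\to[-1,1]$ be multiplicative and vanish outside such a set $\cN$. We call $(\cN,f)$ \emph{admissible} if
\begin{itemize}
\item for some modulus $k_0$, the values $\raz_\cN(p)$ and $f(p)$ at primes $p\nmid k_0$ depend only on $p \bmod k_0$;
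\item the primes in $\cN$ have density $1-\kappa$ among all primes, where $0<\kappa<1$.
\end{itemize}
Examples of such sets $\cN$ are $\cB$, the integers of the form $x^2+xy+y^2$, and the norms of ideals in any abelian number field other than $\mathbb Q$. Put
$$\rho=(\log X)^{-\kappa},\qquad c_f=\lim_{X\to\infty}\frac1{X\rho}\sum_{n\le X}f(n).$$
The limit exists by the Selberg--Delange method. It is positive for $f=\raz_\cN$, when we denote it by $c_\cN$, and it is zero for $f=\lio\raz_\cN$. Theorem~\ref{th:squares} is a special case of our main result.

\begin{Th}\label{th:main}
Let $(\cN,f)$ be admissible. For every compactly supported Riemann integrable $\psi\colon\R\to\C$,
\begin{equation}\label{main}
\lim_{X\to\infty}\frac1{X\rho}\sum_{\substack{n,n'\le X\\ n\ne n'}}f(n)f(n')\psi(\rho(n-n'))=c_f^2\int_\R\psi(u)\,du.
\end{equation}
\end{Th}

For the Liouville function this says that the spectrum is flat. It gives a counterpart of the theorem of \cite{KLRT} in which the support is small as well. Lengths and frequencies are measured in units of the mean spacing.

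\begin{Cor}\label{c:fourier}
Let $(\cN,\raz_\cN)$ be admissible and put
$$S_x(\xi)=\sum_{\substack{x<n\le x+L/\rho\\ n\in\cN}}\lio(n)e(\xi\rho(n-x)).$$
For every $L>0$ and $\xi\in\R$ we have $\frac1X\int_0^X|S_x(\xi)|^2\,dx\to c_\cN L$. For every compact $C\subset\R$,
$$\limsup_{L\to\infty}\limsup_{X\to\infty}\frac1X\int_0^X\sup_{\xi\in C}\Big|\frac{S_x(\xi)}L\Big|^2dx\ll_\cN\Leb(C).$$
\end{Cor}

By the first assertion, the requirement $L\to\infty$ in the second cannot be dropped. We do not prove Conjecture~\ref{conj} in full. Our argument is spectral, and we do not know how to extend it to three or more points. Nor do we address \eqref{FU} for $C=\T$.

\subsection{Strategy of the proofs}
The sum in \eqref{main} is essentially the mean square of a Dirichlet polynomial over $|t|\ll X\rho$, minus its diagonal part. The diagonal is as large as the main term, so an upper bound for the mean square does not suffice.

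A variance argument of Tur\'an--Kubilius type lets us assume that $n=am$ and $n'=a'm'$. Here $a$ and $a'$ are products of $s$ primes from $(P^{1/2},P]$, and $P$ is a large constant. The Dirichlet polynomial then factors as $D(t)G(t)$, with $D$ coming from $a$.

\subsubsection{The major arcs}
Where $D(t)$ is large, we use the multiscale argument of Matom\"aki and Radziwi\l{}\l{} \cite{MR1}, with sieve bounds inserted as in \cite{MR2}. This part follows their method.

\subsubsection{The minor arcs}
Where $D(t)$ is small, we forget the values $f(m)$ and bound the norm of a matrix indexed by pairs $(m,m')$. We first enlarge $\cN$ to a sifted set, in the spirit of the majorants of \cite{GT}. The multiplicative group generated by the primes up to $P$ is amenable, so the matrix splits into blocks of size $\exp(P^{O(1)})$. The norm of a block is controlled by a moment of order $P^{O(1)}$. Up to that order the sifted set behaves like a Poisson process, by a computation modelled on Gallagher's \cite{Ga}. We can therefore apply estimates for random submatrices \cite{RV,Tr}.

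Every loss in this procedure is a fixed power of $P$. The gain comes from the fact that each $m$ has about $P^{s/2}$ or more neighbours, and $s$ is at our disposal.

High moments of matrices were used for the two-point Chowla problem by Helfgott and Radziwi\l{}\l{} \cite{HR} and by Pilatte \cite{Pi1}. There the randomness comes from residues modulo the dilating primes. Here it comes from the sieve.

\medskip
Section~\ref{s:lemmas} collects sieve bounds. Sections~\ref{s:major} and~\ref{s:minor} treat the major and minor arcs, and Sections~\ref{s:proof} and~\ref{s:cor} complete the proofs.

\section{Lemmas for Theorem~\ref{th:main}}\label{s:lemmas}

\subsection{Conventions}
Fix an admissible pair $(\cN,f)$ and put $T=X\rho$. Let $\cQ$ be the set of primes outside $\cN$. Let $\cN^*\supset\cN$ be the set of positive integers that are not exactly divisible by any prime of $\cQ$. An integer is \emph{regular} if all its prime factors lie in $\cN$.

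Implied constants may depend on $\cN$, $f$ and the test functions $\phi,\psi$ introduced below. They do not depend on $P$ unless this is indicated. We always take $X$ large in terms of all other parameters. Mertens' estimates in arithmetic progressions are used without comment.

Put $\fg(h)=\prod_{q\in\cQ,\,q\mid h}(1+1/q)$. Expanding $\fg^C$ as a divisor sum gives, for fixed $C$, any $Y>0$ and any regular $W$,
\begin{equation}\label{gsum}
\sum_{0<|h|\le Y}\fg(h)^C\ll Y,\qquad
\sum_{\substack{0<|h|\le Y\\ h\equiv b\bmod W}}\fg(h)^C\ll\frac YW+(\log(2+Y))^{O(1)}.
\end{equation}

\subsection{Sieve bounds}
We use the fundamental lemma \cite[Lemma 6.8]{FI} in the following form.

\begin{Lemma}\label{l:FL}
Let $z\ge2$, $j\ge1$, $K>1$ and $v\ge 9j+1$. For each prime $q<z$ let $\mathcal E_q$ be a union of residue classes modulo $q^2$, of density $g(q)<1$. Suppose that
$$\prod_{w\le q<z}(1-g(q))^{-1}\le K(\log z/\log w)^j\qquad(2\le w<z).$$
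Then the number of integers in an interval $I$ that lie in no $\mathcal E_q$ is
$$\big(1+O(e^{9j-v}K^{10})\big)|I|\prod_{q<z}(1-g(q))+O(z^{3v}),$$
with absolute implied constants.
\end{Lemma}

\begin{Lemma}\label{l:upper}
Let $k\le3$, and let $a_ix+b_i$ $(i\le k)$ be integer linear forms with
$$\fd=\prod_ia_i\prod_{i<i'}(a_ib_{i'}-a_{i'}b_i)\ne0.$$
In an interval $I$ of length at least $X^{1/10}$, the number of $x$ for which all the forms take values in $\cN^*$ is $\ll|I|\rho^k\fg(\fd)^k$.

Suppose moreover that $a_1=1$ and $2\le z_1\le z_2\le\exp((\log X)^{7/8})$. If we also require that $x+b_1$ has no prime factor in $\cN\cap(z_1,z_2]$, the bound is multiplied by $(\log z_1/\log z_2)^{1-\kappa}$.
\end{Lemma}

\begin{proof}
For $q\in\cQ$ with $q\nmid\fd$, the $k$ events $q\,\|\,a_ix+b_i$ are disjoint and each has density $1/q-1/q^2$. Apply Lemma~\ref{l:FL} with $j=3$, $v=30$ and $z=X^{1/1200}$, using only primes greater than $10$. For the second assertion, sift also by the primes of $\cN\cap(z_1,z_2]$.
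\end{proof}

Fix a large constant $C_0$, depending on the test functions. Let $\nu$ be the measure on pairs of distinct $n,n'\in\cN^*\cap[1,C_0X]$ that gives $(n,n')$ the mass
$$\frac1{X\rho}\,(1+\rho|n-n'|)^{-2}.$$

\begin{Lemma}\label{l:nu}
The following estimates hold, and also hold with $n$ and $n'$ interchanged.
\begin{enumerate}
\item[(i)] $\nu(n\in I)\ll|I|/X$ for every interval $I$ of length at least $X^{1/2}$. In particular $\nu$ has bounded mass.
\item[(ii)] $\nu(n\equiv b,\ n'\equiv b'\bmod W)\ll W^{-2}$ for fixed regular $W$.
\item[(iii)] $\nu(p^2\mid n\text{ for some }p>z_1)\ll1/z_1$ for fixed $z_1$.
\item[(iv)] $\nu(n\text{ has no prime factor in }\cN\cap(z_1,z_2])\ll(\log z_1/\log z_2)^{1-\kappa}$, uniformly for $z_1,z_2$ as in Lemma~\ref{l:upper}.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $h=n'-n$, apply Lemma~\ref{l:upper}, and sum over $h$ by \eqref{gsum}. For (i) and (iv) use the forms $x,\,x+h$. For (ii) use $Wx+b,\,Wx+b+h$ with $h\equiv b'-b\bmod W$. For (iii) use $p^2x,\,p^2x+h$ when $p\le X^{1/10}$; the larger primes account for only $O(X^{9/10})$ values of $n$.
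\end{proof}

\begin{Lemma}\label{l:pairs}
Let $X^{1/2}\le M,M'\le X^2$ and $\upsilon>0$. Let $\gamma$ be a ratio of two regular integers not exceeding $X^{1/10}$. The number of pairs $m,m'\in\cN^*$ with
$$m\asymp M,\qquad m'\asymp M',\qquad 0<|\log(\gamma m/m')|\le\upsilon$$
is $\ll\rho^2MM'\upsilon$.
\end{Lemma}

\begin{proof}
For $\upsilon\ge1$ use the case $k=1$ of Lemma~\ref{l:upper}. Otherwise write $\gamma=d/d'$ in lowest terms. Then $h=dm-d'm'$ satisfies $0<|h|\ll\upsilon d'M'$. For given $h$ we have $m=m_0+d'x$ and $m'=m_0'+dx$, with $x$ in an interval of length $O(M/d')$. Lemma~\ref{l:upper} bounds the number of such $x$ by $O(\rho^2\fg(h)^2M/d')$. Now use \eqref{gsum}.
\end{proof}

\subsection{A mean value estimate}
A \emph{prime polynomial of length $Y\ge 2$} is a sum
$$Q(t)=\sum_{Y\le p\le 2Y,\ p\in\cN}a_pp^{-1-it},\qquad|a_p|\le1.$$
Since $\sum_{Y\le p\le 2Y}1/p\le1$, we have $|Q(t)|\le1$.

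\begin{Lemma}\label{l:mean}
Let $X^{1/2}\le M\le X^2$ and $G(t)=\sum_{m\asymp M}g(m)m^{-1-it}$, where $|g|\le\raz_{\cN^*}$. Let $Q$ be a prime polynomial of length $Y$, and let $\ell\ge0$ be an integer with $(2Y)^\ell\le X^{1/10}$. For $T_1\ge1$,
$$\int_{|t|\le T_1}|Q(t)^\ell G(t)|^2\,dt\ll\rho^2+(\ell+1)^\ell\frac{\rho T_1}{MY^\ell}.$$
\end{Lemma}

\begin{proof}
Let $\beta_d$ be the sum of $1/(p_1\cdots p_\ell)$ over the representations $d=p_1\cdots p_\ell$ with $p_i\in\cN\cap[Y,2Y]$. Thus $\sum_d\beta_d\le1$. Majorizing the range of integration by a Fej\'er kernel, we bound the integral by
$$\ll\frac{T_1}{M^2}\sum_{d,d'}\beta_d\beta_{d'}\,\big|\{m,m'\in\cN^*\colon m,m'\asymp M,\ |\log(dm/d'm')|\le1/T_1\}\big|.$$
By Lemma~\ref{l:pairs}, the terms with $dm\ne d'm'$ contribute $O(\rho^2)$.

If $dm=d'm'$, then $m$ is $d'/(d,d')$ times an element of $\cN^*$. So there are $O(\rho M(d,d')/Y^\ell)$ such pairs. Finally,
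$$\sum_{d'}\beta_{d'}(d,d')\le\Big(\sum_{Y\le p\le2Y}\frac{(d,p)}p\Big)^\ell\le(\ell+1)^\ell.\qedhere$$
\end{proof}

\section{The major arcs}\label{s:major}

\subsection{Typical factorizations}
From now on $s=2000$ and $P$ is a large integer. Let $\cP=\cN\cap\{p\colon P^{1/2}<p\le P\}$. Let $\phi$ be a real Lipschitz function with compact support in $(0,\infty)$.

Put $Z_0=\log P$ and $Z_j=Z_{j-1}^4$. Let $J$ be the largest index with $Z_J\le(\log X)^{1/2}$. Define disjoint sets of primes
\begin{align*}
\cR_j&=\{p\in\cN\colon Z_j^{1/2}<\log p\le Z_j\}\qquad(1\le j\le J),\\
\cR_{J+1}&=\{p\in\cN\colon(\log X)^{3/4}<\log p\le(\log X)^{7/8}\}.
\end{align*}
Let $\omega_j(n)$ and $\Omega_j(n)$ count the prime factors of $n$ in $\cR_j$, without and with multiplicity. With the convention $0/0=0$, set
$$\sigma(n)=\prod_{j=1}^{J+1}\frac{\omega_j(n)}{\Omega_j(n)}\in[0,1].$$

Let $\tilde f$ be the multiplicative function with $\tilde f(p^k)=f(p^k)$ for $p\le P^{1/2}$ and $\tilde f(p^k)=f(p)^k$ for $p>P^{1/2}$. It is supported on $\cN^*$. Put $g_*(n)=\tilde f(n)\sigma(n)$ if $n$ has no prime factor in $\cP$, and $g_*(n)=0$ otherwise.

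Define $g_j$ in the same way as $g_*$, but with the factor $\omega_j/\Omega_j$ replaced by $1/(\Omega_j+1)$. We then have the Ramar\'e type identity
\begin{equation}\label{ramare}
g_*(n)=\sum_{pm=n,\ p\in\cR_j}f(p)g_j(m),
\end{equation}
and the absolute values of the terms on the right sum to at most $\raz_{\cN^*}(n)$.

\subsection{The estimate}
\begin{Prop}\label{p:major}
Let $X/P^s\le M\le X$ and $G(t)=\sum_mg_*(m)\phi(m/M)m^{-1-it}$. Let $Q$ be a prime polynomial of length $Y_0\in[P^{1/2},P]$, and let
$$\cT=\{t\colon X^{1/4}\le|t|\le C_0T,\ |Q(t)|>Y_0^{-1/10}\}.$$
Then $\int_\cT|G(t)|^2\,dt\ll\rho^2\exp(-(\log P)^{3/2})$.
\end{Prop}

\begin{proof}
Put $K_j=\exp(Z_{j-1}^{3/2})$ for $1\le j\le J$, and $K_{J+1}=\log X$. Split the range defining $\cR_j$ into at most $K_j^2$ pieces $(Y,(1+1/K_j)Y]$. Let $Q_{j,Y}(t)$ be the sum of $f(p)p^{-1-it}$ over the primes of $\cR_j$ in this piece, and let
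$$G_{j,Y}(t)=\sum_mg_j(m)\phi(Ym/M)m^{-1-it}.$$
By \eqref{ramare} and the Lipschitz property of $\phi$,
\begin{equation}\label{split}
G=\sum_YQ_{j,Y}G_{j,Y}+E_j,\qquad\int_{|t|\le C_0T}|E_j|^2\,dt\ll\rho^2P^sK_j^{-2}.
\end{equation}
Indeed, $E_j$ has coefficients $O(1/K_j)$ supported on $\cN^*$, so Lemma~\ref{l:mean} applies with $\ell=0$.

Let $\alpha_0=1/10$ and $\alpha_j=\alpha_{j-1}+Z_{j-1}^{-1/4}$, so that $\alpha_j\le1/5$. We regard $Q$ as the only polynomial $Q_{0,Y_0}$ of level $0$. For $1\le j\le J$, let $\cT_j$ be the set of $t\in\cT$ for which $j$ is the least index such that $|Q_{j,Y}(t)|\le Y^{-\alpha_j}$ for all $Y$. Let $\mathcal U$ be the rest of $\cT$.

\smallskip
\emph{The sets $\cT_j$.} Write $Z=Z_{j-1}$. For $t\in\cT_j$, one of at most $K_j$ polynomials of level $j-1$ satisfies $|Q_{j-1,Y'}(t)|>Y'^{-\alpha_{j-1}}$. We have
$$Z^{1/2}\le\log Y'\le Z,\qquad Z^2\le\log Y\le Z^4.$$
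With $\ell=\lceil\log Y/\log Y'\rceil$, it follows that
$$\int_{\cT_j}\Big|\sum_YQ_{j,Y}G_{j,Y}\Big|^2dt\le K_j^5\max_{Y,Y'}Y^{-2\alpha_j}Y'^{2\ell\alpha_{j-1}}\int_{|t|\le C_0T}|Q_{j-1,Y'}^\ell G_{j,Y}|^2dt.$$
Since $Y'^\ell\ge Y$, Lemma~\ref{l:mean} bounds the last integral by $O(\rho^2P^s(\ell+1)^\ell)$. Also
$$Y'^{2\ell\alpha_{j-1}}\le e^ZY^{2\alpha_{j-1}},\qquad(\ell+1)^\ell\le Y^{8Z^{-1/2}\log Z}\le Y^{Z^{-1/4}}.$$
The whole expression is therefore $\ll\rho^2P^sK_j^5e^Z\exp(-Z^{7/4})\le\rho^2/K_j$. By \eqref{split}, the sets $\cT_j$ together contribute $O(\rho^2/K_1)$, which is acceptable.

\smallskip
\emph{The set $\mathcal U$.} We use three standard estimates. Let $\mathcal V\subset[-X,X]$ be $1$-separated.
\begin{enumerate}
\item[(a)] If a prime polynomial of length $Y$ has absolute value at least $Y^{-1/5}$ on $\mathcal V$, then $|\mathcal V|\ll X^{2/5}Y^{2/5}\exp(2\log X\log\log X/\log Y)$; see \cite[Lemma 8]{MR1}.
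\item[(b)] $\sum_{t\in\mathcal V}|\sum_{n\le N}a_nn^{-it}|^2\ll(N+|\mathcal V|X^{1/2})\log X\sum_n|a_n|^2$; see \cite[Theorem 9.6]{IK}.
\item[(c)] $Q_{J+1,Y}(t)\ll(\log X)^{-10}$ for $X^{1/4}\le|t|\le X$. This follows from the Vinogradov--Korobov zero-free region for the $L$-functions of characters modulo $k_0$ \cite[\S9.5]{Mo}, because $f(p)$ is periodic and $\log Y\ge(\log X)^{3/4}$.
\end{enumerate}
At each $t\in\mathcal U$ some $Q_{J,Y}$ exceeds $Y^{-1/5}$ in absolute value, and $(\log X)^{1/16}\le\log Y\le(\log X)^{1/2}$. By (a), $\mathcal U$ is covered by $X^{2/5+o(1)}$ unit intervals. By (b), $\int_{\mathcal U}|G_{J+1,Y}|^2\,dt\ll\log X$. Now \eqref{split} with $j=J+1$ and (c) give
$$\int_{\mathcal U}|G|^2\,dt\ll(\log X)^{-15}+\rho^2P^s(\log X)^{-2}=o(\rho^2).\qedhere$$
\end{proof}

\section{The minor arcs}\label{s:minor}

\subsection{The statement}
Let $r=|\cP|\ll P/\log P$, and let $\Gamma$ be the subgroup of $\mathbb Q^\times$ generated by $\cP$. A \emph{trigonometric polynomial} is a finite sum $\Phi(t)=\sum_{\gamma\in\Gamma}c_\gamma\gamma^{-it}$. We also view $\Phi$ as a function on $\T^r$, through the variables $(p^{-it})_{p\in\cP}$, and its norms are taken there. Its \emph{degree} is the largest absolute value of an exponent of a prime in any $\gamma$ with $c_\gamma\ne0$.

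Let $A,A'\in[P^{s/2},P^s]$, and put $M=X/A$ and $M'=X/A'$. Let $g,g'$ be real functions bounded by $1$, supported on $m\asymp M$ and $m'\asymp M'$ respectively. We assume that both are supported on elements of $\cN^*$ that have no prime factor in $\cP$ or in $\cQ\cap(P,\infty)$.

For a Schwartz function $\psi$ define
\begin{equation}\label{Bdef}
B(\Phi)=\sum_\gamma c_\gamma B_\gamma,\qquad B_\gamma=T\sum_{\substack{m,m'\\ \gamma m\ne m'}}\frac{g(m)g'(m')}{mm'}\,\psi\Big(T\log\frac{\gamma m}{m'}\Big).
\end{equation}
Here $\gamma m=m'$ is possible only when $\gamma=1$ and $m=m'$. By Lemma~\ref{l:pairs}, for each fixed $\gamma$,
\begin{equation}\label{trivial}
T\sum_{\gamma m\ne m'}\frac{|g(m)g'(m')|}{mm'}\,(1+|u|)|\psi(u)|\ll\rho^2,\qquad u=T\log\frac{\gamma m}{m'},
\end{equation}
with an implied constant independent of $\gamma$. No multiplicativity of $g$ or $g'$ is assumed in the next result.

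\begin{Prop}\label{p:minor}
Suppose that $\Phi$ has degree at most $P^{101}$, and that
$$\|\Phi\|_\infty\ll P^{-50},\qquad\|\Phi\|_2\ll(AA')^{-1/2}.$$
Then $B(\Phi)\ll\rho^2P^{-14}$.
\end{Prop}

\subsection{Lemmas for Proposition~\ref{p:minor}}
The first lemma is a consequence of \cite[Theorem 1.1]{Tr}. We write $\|\cdot\|$ for the operator norm.

\begin{Lemma}\label{l:tropp}
Let $H$ be a Hermitian $n\times n$ matrix with zero diagonal. Let $\Xi_0$ be a diagonal matrix whose entries are independent $\{0,1\}$-valued random variables of mean $\delta$. For $b\ge2$ and $b'=\max(b,2\log n)$,
$$\big(\E\|\Xi_0H\Xi_0\|^b\big)^{1/b}\ll b'\max_{i,j}|H_{ij}|+\Big(b'\delta\max_j\sum_i|H_{ij}|^2\Big)^{1/2}+\delta\|H\|,$$
with an absolute implied constant.
\end{Lemma}

Set
$$E=\lceil e^{P^2}\rceil,\quad k=P^4,\quad\theta=e^{-P^8},\quad\eta=\theta^5,\quad w=e^{P^9},\quad z=X^{1/P^9},$$
and let $\cF=\{\prod_{p\in\cP}p^{e_p}\colon0\le e_p<E\}$. Then $\log(E|\cF|)\ll P^3/\log P$.

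Let $\cM$ be the set of integers with no prime factor in $\cP\cup(\cQ\cap(w,z))$. It contains the supports of $g$ and $g'$. Let $\rho_0$ be the product of $1-1/p$ over these primes. Then
\begin{equation}\label{rho0}
\rho\ll\rho_0\ll P^{18}\rho.
\end{equation}

Given $y>0$, we say that $m$ \emph{lies at} $(x,\beta)\in\R\times\cF$ if $m=y\beta e^{x/T}$. The next lemma shows that, for random $y$, the resulting configuration of points of $\cM$ has approximately Poisson moments.

\begin{Lemma}\label{l:poisson}
Let $Y\asymp_PX$, let $y$ be uniform in $[Y,(1+\eta)Y]$, and put $\mu_\beta=\rho_0Y\beta/T$. Let $j\le2k$ and $\beta_1,\dots,\beta_j\in\cF$. Let $I_1,\dots,I_j\subset[0,E+1]$ be intervals of length at least $\theta^3$. The expected number of tuples of distinct $m_1,\dots,m_j\in\cM$, with $m_i$ lying in $I_i\times\{\beta_i\}$, is
$$(1+O(\theta))\prod_{i\le j}\mu_{\beta_i}|I_i|.$$
\end{Lemma}

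\begin{proof}
Let $W=\prod_{p\in\cP}p$ and $n=\lfloor y/W\rfloor$. Write $m_i=W\beta_in+b_i$. The position condition on $m_i$ confines $b_i$ to an interval with endpoints
$$Y\beta_i(x+O(\eta E))/T+O_P(1),$$
where $x$ runs over the endpoints of $I_i$. We have $Y/T\asymp_P1/\rho\to\infty$. So this interval is sandwiched between two intervals that do not depend on $y$, both of length $(1+O(\theta/k))Y\beta_i|I_i|/T$. It suffices to count with each $b_i$ in such a fixed interval $J_i$, and with $n$ uniform in an interval of length $\gg_PX$.

The tuples $b=(b_i)$ to be considered are those with $(b_i,W)=1$ for all $i$, and with $b_i\ne b_{i'}$ whenever $i\ne i'$ and $\beta_i=\beta_{i'}$. Their number is $(1+o(1))\prod_i(|J_i|\varphi(W)/W)$. For such tuples, the integers
$$\fd_{ii'}=\beta_ib_{i'}-\beta_{i'}b_i\qquad(i\ne i')$$
are $O_P(1/\rho)$. They are non-zero, because each $\beta_i$ is composed of primes dividing $W$, whereas each $b_i$ is coprime to $W$.

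Fix $b$, and apply Lemma~\ref{l:FL} in dimension $j$ with $K=2$ and $v=P^9/4$. The choice $K=2$ is permissible since $\log w$ is much larger than $j$. The proportion of $n$ for which all $m_i$ lie in $\cM$ is
$$(1+O(\theta))\prod_{q\in\cQ\cap(w,z)}\Big(1-\frac{\nu_q}q\Big).$$
Here $\nu_q\le j$, with equality unless $q$ divides some $\fd_{ii'}$. The ratio of this product to $\prod_q(1-1/q)^j$ lies between $1-O(j^2/w)$ and $\prod_{i<i'}h(\fd_{ii'})$, where
$$h(\fd)=\prod_{q\mid\fd,\ q>w}(1+2j/q).$$

It remains to show that the last product has average $1+O(\theta)$ over $b$. By H\"older's inequality, it is enough to show this for each $h(\fd_{ii'})^{j^2}$. We have
$$h(\fd)^{j^2}\le\sum_{d\mid\fd}\frac{(4j^3)^{\omega(d)}}d,$$
where $d$ is squarefree with all prime factors greater than $w$. Only $d\ll_P1/\rho$ occur, and such a $d$ divides $\fd_{ii'}$ for a proportion $O(1/d)+O_P(\rho)$ of the tuples. So the average is $1+O(j^3/w)+o(1)=1+O(\theta)$.
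\end{proof}

\subsection{Proof of Proposition~\ref{p:minor}}
\emph{Step 1: removing large coefficients.} Let $\tau=(AA')^{-1/2}P^{-s/4}$. By the bound for $\|\Phi\|_2$, the sum of $|c_\gamma|$ over $\gamma=1$ and over all $\gamma$ with $|c_\gamma|>\tau$ is
$$\ll(AA')^{-1/2}P^{s/4}\le P^{-s/4}.$$
Deleting these terms preserves the hypotheses. By \eqref{trivial} it changes $B(\Phi)$ by $O(\rho^2P^{-s/4})$. We may thus assume that $c_1=0$ and $|c_\gamma|\le\tau$ for all $\gamma$.

\smallskip
\emph{Step 2: localization.} On $\R\times\cF$, with the product of Lebesgue and counting measure, consider the kernel
$$\cK((x,\beta),(x',\beta'))=c_{\beta'/\beta}\,\psi(x-x').$$
It is the compression of a convolution operator on $\R\times\Gamma$. So its norm on $L^2$ is $O(\|\Phi\|_\infty)$, and its rows and columns have $L^2$ norm $O(\|\Phi\|_2)$. For $y>0$ put
$$\Sigma(y)=\sum\frac{g(m)g'(m')}{mm'}\,\cK((x,\beta),(x',\beta')),$$
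where the sum is over all $m$ and $m'$ lying at points $(x,\beta)$ and $(x',\beta')$ of $[0,E]\times\cF$. With $\gamma=\beta'/\beta$ and $u=T\log(\gamma m/m')$ we have $u=x-x'$. Hence
$$\frac{T^2}{E|\cF|}\int_0^\infty\Sigma(y)\frac{dy}y=T\sum_\gamma c_\gamma\frac{|\cF\cap\gamma^{-1}\cF|}{|\cF|}\sum_{m,m'}\frac{g(m)g'(m')}{mm'}\psi(u)\Big(1-\frac{|u|}E\Big)_+.$$
The bound on the degree gives $|\cF\cap\gamma^{-1}\cF|/|\cF|=1+O(rP^{101}/E)$, and
$$\sum_\gamma|c_\gamma|\le(2P^{101}+1)^r=e^{O(P)}.$$
By \eqref{trivial}, the right-hand side above therefore differs from $B(\Phi)$ by $O(\rho^2e^{-P})$.

\smallskip
\emph{Step 3: discretization.} Fix $Y$, and let $y$ be uniform in $[Y,(1+\eta)Y]$. The only terms in $\Sigma(y)$ are those with
$$\beta\in\cF_1=\{\beta\in\cF\colon Y\beta\asymp M\},\qquad\beta'\in\cF_2=\{\beta\in\cF\colon Y\beta\asymp M'\}.$$
We may assume that both sets are non-empty, so that $Y\asymp_PX$. Put $\mu=\rho_0M/T$ and $\mu'=\rho_0M'/T$. Then $\mu_\beta\asymp\mu$ on $\cF_1$ and $\mu_\beta\asymp\mu'$ on $\cF_2$. By \eqref{rho0},
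$$1/A\ll\mu\ll P^{18},\qquad1/A'\ll\mu'\ll P^{18}.$$

Let $\delta=\theta^2$. For each $\beta\in\cF_1\cup\cF_2$, cover $[0,E]\times\{\beta\}$ by consecutive cells of length $\delta/\mu_\beta$. These lengths lie in $[\theta^3,\theta]$. Call the cells $C_1,\dots,C_n$, and write $\mu_i$ for the value of $\mu_\beta$ on $C_i$. We have $N:=n\delta\le e^{P^3}$.

If $C_i$ lies over $\cF_1$ and $C_j$ over $\cF_2$, let $H_{ij}$ be $(\mu_i\mu_j)^{-1/2}$ times the average of $\cK$ on $C_i\times C_j$. Otherwise let $H_{ij}=0$. The matrix $H$ has zero diagonal since $c_1=0$. As $|C_i|=\delta/\mu_i$, the matrix $\delta H$ is a compression of $\cK$, written in the orthonormal system $|C_i|^{-1/2}\raz_{C_i}$. Thus
\begin{equation}\label{Hbounds}
\begin{gathered}
\delta\|H\|\ll P^{-50},\qquad\max_{i,j}|H_{ij}|\ll\frac\tau{\sqrt{\mu\mu'}}\ll P^{-s/4},\\
\delta\max_j\sum_i\big(|H_{ij}|^2+|H_{ji}|^2\big)\ll\frac{\|\Phi\|_2^2}{\min(\mu,\mu')}\ll P^{-s/2}.
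\end{gathered}
\end{equation}

\smallskip
\emph{Step 4: comparison with a random submatrix.} Let $\xi_i$ be the number of elements of $\cM$ lying in $C_i$, and let $\Xi=\operatorname{diag}(\xi_i)$. Suppose that $j\le2k$ and that $i_1,\dots,i_j$ take $v$ distinct values. We claim that
\begin{equation}\label{moments}
\E_y\,\xi_{i_1}\cdots\xi_{i_j}=(1+O(\theta))\delta^v.
\end{equation}
To see this, expand each power of a $\xi_i$ in falling factorials and apply Lemma~\ref{l:poisson}. The term of first order in every variable gives $(1+O(\theta))\delta^v$. The other terms give $O((2k)^{2k}\delta^{v+1})=O(\theta\delta^v)$.

Write $H=H'+iH''$ with $H',H''$ Hermitian. Both satisfy \eqref{Hbounds}. Apply Lemma~\ref{l:tropp} to $H'$ with $b=4k$, so that $b'\ll P^8$. The $L^{4k}$ norm of $\|\Xi_0H'\Xi_0\|$ is then at most $C_1P^{-50}$, for some constant $C_1\ge1$. The rank of $\Xi_0H'\Xi_0$ is at most $\Tr\Xi_0$, so the Cauchy--Schwarz inequality gives
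$$\E\Tr(H'\Xi_0)^{2k}\le(N+1)(C_1P^{-50})^{2k}.$$
The moments of the entries of $\Xi_0$ are exactly $\delta^v$. Expanding the traces and using \eqref{moments}, we get
$$\big|\E_y\Tr(H'\Xi)^{2k}-\E\Tr(H'\Xi_0)^{2k}\big|\ll\theta\max_{i,j}|H'_{ij}|^{2k}\,\E(\Tr\Xi_0)^{2k}.$$
Here $\E(\Tr\Xi_0)^{2k}\le(N+2k)^{2k}\le1/\theta$, so the difference is $O(P^{-100k})$. Now $\|\Xi^{1/2}H'\Xi^{1/2}\|^{2k}\le\Tr(H'\Xi)^{2k}$, and $(N+2)^{1/2k}\ll1$. The same argument applies to $H''$. We conclude that
\begin{equation}\label{norm}
\big(\E_y\|\Xi^{1/2}H\Xi^{1/2}\|^2\big)^{1/2}\ll P^{-50}.
\end{equation}

\smallskip
\emph{Step 5: conclusion.} Let $N_l$ be the sum of $\xi_i$ over the cells over $\cF_l$, for $l=1,2$. Since $E\mu,E\mu'\ge1$, \eqref{moments} gives
$$(\E_yN_1^2)^{1/2}\ll E\mu|\cF_1|,\qquad(\E_yN_2^2)^{1/2}\ll E\mu'|\cF_2|.$$
Replacing $\cK$ by its averages on products of cells changes $\Sigma(y)$ by $O(\theta N_1N_2/MM')$. The new sum has the form $\sum_{i,j}H_{ij}u_iu_j'$, with
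$$u_i\ll\sqrt\mu\,\xi_i/M,\qquad u_j'\ll\sqrt{\mu'}\,\xi_j/M'.$$
Therefore
$$MM'\,|\Sigma(y)|\ll\|\Xi^{1/2}H\Xi^{1/2}\|\sqrt{\mu\mu'N_1N_2}+\theta N_1N_2.$$
We now use \eqref{norm}, the Cauchy--Schwarz inequality, the bound $\theta E|\cF|\le P^{-50}$ and the identity $\mu\mu'/MM'=\rho_0^2/T^2$. They give
$$\E_y|\Sigma(y)|\ll\frac{\rho_0^2}{T^2}P^{-50}E\,(|\cF_1|+|\cF_2|).$$
Sum this with weight $\eta$ over the integer powers $Y$ of $1+\eta$. Each $\beta\in\cF$ belongs to $\cF_1\cup\cF_2$ for $O(1/\eta)$ values of $Y$. Hence
$$\frac{T^2}{E|\cF|}\int_0^\infty|\Sigma(y)|\frac{dy}y\ll\rho_0^2P^{-50}\ll\rho^2P^{-14}.$$
By Step 2, this proves the proposition.\qed

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

\subsection{Test functions of mean zero}
For a real function $F$ supported on integers $n\asymp X$ of $\cN^*$, write
$$\mathrm{Off}_\psi(F)=T\sum_{n\ne n'}\frac{F(n)F(n')}{nn'}\,\psi\Big(T\log\frac n{n'}\Big).$$
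The sum of the absolute values of the terms indexed by any set $\mathcal E$ of pairs is
\begin{equation}\label{dom}
\ll\rho^2\,\sup_u(1+|u|)^2|\psi(u)|\int_{\mathcal E}|F(n)F(n')|\,d\nu.
\end{equation}
We write $\phi_X(n)=\phi(n/X)$, with $\phi$ as in Section~\ref{s:major}.

\begin{Prop}\label{p:zero}
If $\psi$ is continuous and compactly supported and $\int\psi=0$, then $\mathrm{Off}_\psi(f\phi_X)=o(\rho^2)$.
\end{Prop}

\begin{proof}
Put $\widehat\psi(\xi)=\int\psi(u)e^{i\xi u}\,du$. Convolve $\psi$ with a Schwartz approximate identity whose Fourier transform has compact support. By \eqref{dom}, it is enough to treat instead a Schwartz function $\psi$ with $\widehat\psi$ supported in $[-C_0,C_0]$ and $\widehat\psi(0)=0$.

\smallskip
\emph{Step 1: inserting $s$ prime factors.} Let $\varpi_P(n)$ be $1/s!$ times the number of representations
$$n=p_1\cdots p_sm,\qquad p_i\in\cP,\quad m\text{ has no prime factor in }\cP.$$
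This function takes values in $[0,1]$ and has period $\prod_{p\in\cP}p^{s+1}$. Its mean is
$$\pi_P=\frac1{s!}\Big(\sum_{p\in\cP}\frac1p\Big)^s\prod_{p\in\cP}\Big(1-\frac1p\Big)\gg1.$$
We shall prove that, for every large $P$,
\begin{equation}\label{goal}
\mathrm{Off}_\psi(f\varpi_P\phi_X)\ll\rho^2(\log P)^{\kappa-1}.
\end{equation}

Assume this for the moment. Take $P_i=P_0^{2^i}$ for $1\le i\le I$, so that the corresponding sets $\cP$ are disjoint. Let
$$U(n,n')=\frac1I\sum_{i\le I}\pi_{P_i}^{-2}\varpi_{P_i}(n)\varpi_{P_i}(n').$$
This function has a regular period $W$. If $n,n'$ are independent and uniform modulo $W$, the summands are independent, bounded and of mean $1$. So $U$ has variance $O(1/I)$, and Lemma~\ref{l:nu}(ii) gives $\int|U-1|\,d\nu\ll I^{-1/2}$. By \eqref{dom} and \eqref{goal},
$$\limsup_{X\to\infty}\rho^{-2}|\mathrm{Off}_\psi(f\phi_X)|\ll I^{-1/2}+(\log P_0)^{\kappa-1}.$$
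The proposition follows on letting $I$ and $P_0$ tend to infinity.

\smallskip
\emph{Step 2: factorization.} We turn to \eqref{goal}. We have $f(n)=\tilde f(n)\sigma(n)$ unless $p^2\mid n$ for some $p>P^{1/2}$, or $n$ has no prime factor in some $\cR_j$. By Lemma~\ref{l:nu}(iii) and (iv), the pairs involving such an integer have $\nu$-measure
$$\ll P^{-1/2}+\sum_{j\ge1}Z_j^{(\kappa-1)/2}+(\log X)^{(\kappa-1)/8}\ll(\log P)^{\kappa-1}.$$
So we may replace $f\varpi_P$ by
$$\tilde f(n)\sigma(n)\varpi_P(n)=\frac1{s!}\sum_{\substack{p_1\cdots p_sm=n\\ p_i\in\cP}}f(p_1)\cdots f(p_s)g_*(m).$$

Split $(P^{1/2},P]$ into at most $(\log P)^2$ pieces $(Y,(1+1/\log P)Y]$. When each $p_i$ lies in the piece starting at $Y_i$, put $A=Y_1\cdots Y_s$ and replace $\phi(n/X)$ by $\phi(Am/X)$. By \eqref{dom}, the total error is $O(\rho^2/\log P)$.

We are left with at most $(\log P)^{4s}$ sums of the form $B(D\overline{D'})$, in the notation \eqref{Bdef}. Here $g(m)=g_*(m)\phi(m/M)$ with $M=X/A$, and $D=Q_1\cdots Q_s$, where $Q_i$ is a prime polynomial of length $Y_i$ supported on $\cP$. The objects $A',M',g',D'$ are of the same kind. It suffices to show that
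\begin{equation}\label{box}
B(D\overline{D'})\ll\rho^2P^{-14}.
\end{equation}

\smallskip
\emph{Step 3: separating the arcs.} We have $|D|\le1$. Every integer occurring in $D^\ell$ is at least $A^\ell$ and has at most $(s\ell)!$ representations. Hence
\begin{equation}\label{Dmom}
\|D\|_{2\ell}^{2\ell}\le(s\ell)!\,A^{-\ell},
\end{equation}
and the same holds for $D'$ and $A'$. Put $R=P^{100}$ and
$$\Theta=\big(1-(1-|D|^2)^R\big)^{40}.$$
This is a trigonometric polynomial with $0\le\Theta\le1$, and
\begin{equation}\label{Theta}
\Theta\le(R|D|^2)^{40},\qquad1-\Theta\le40(1-|D|^2)^R.
\end{equation}

The polynomial $\Phi_1=D\overline{D'}(1-\Theta)$ has degree at most $P^{101}$. By \eqref{Dmom} and \eqref{Theta},
$$\|\Phi_1\|_\infty\ll R^{-1/2}=P^{-50},\qquad\|\Phi_1\|_2\le\|D\|_4\|D'\|_4\ll(AA')^{-1/2}.$$
So Proposition~\ref{p:minor} gives $B(\Phi_1)\ll\rho^2P^{-14}$.

Now let $\Phi_2=D\overline{D'}\Theta$, with constant term $c_1$. Put $G(t)=\sum_m g(m)m^{-1-it}$, and define $G'$ from $g'$ in the same way. Fourier inversion gives
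\begin{equation}\label{inv}
B(\Phi_2)=\frac1{2\pi}\int_\R\widehat\psi(t/T)\Phi_2(t)G(t)\overline{G'(t)}\,dt-c_1T\psi(0)\sum_m\frac{g(m)g'(m)}{m^2}.
\end{equation}
By \eqref{Dmom} and \eqref{Theta}, $|c_1|\le R^{40}\|D\|_{80}^{80}\ll P^{-2s}$. The last term of \eqref{inv} is therefore $\ll P^{-2s}T\rho/M\le\rho^2P^{-s}$.

By Lemma~\ref{l:mean}, the integrals of $|G|^2$ and $|G'|^2$ over $|t|\le C_0T$ are $O(\rho^2P^s)$. We split the integral in \eqref{inv} into three parts.
\begin{itemize}
\item If $|t|<X^{1/4}$, then $\widehat\psi(t/T)\ll X^{1/4}/T$. This range contributes $O(X^{1/2}/T)=o(\rho^2)$.
\item If $|Q_i(t)|\le Y_i^{-1/10}$ for all $i$, then $|D(t)|^2\le P^{-s/10}=P^{-200}$. By \eqref{Theta}, $\Theta(t)\le P^{-2s}$. These $t$ contribute $O(\rho^2P^{-s})$.
\item On the remaining set we apply Proposition~\ref{p:major} to $G$ and each $Q_i$. By the Cauchy--Schwarz inequality, this set contributes $O(\rho^2P^{s/2}\exp(-\frac12(\log P)^{3/2}))$.
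\end{itemize}
This proves \eqref{box}, and with it the proposition.
\end{proof}

\subsection{Completion of the proof}
Let $V_X(\psi)$ be the expression under the limit in \eqref{main}.

\smallskip
\emph{Mean zero.} Suppose that $\psi$ is continuous and compactly supported, with $\int\psi=0$. We claim that $V_X(\psi)\to0$.

By Lemma~\ref{l:nu}(i), we may replace the conditions $n,n'\le X$ by a weight $\chi(n/X)$, where $\chi$ is continuous with compact support in $(0,\infty)$. Given $\vep>0$, take finitely many real Lipschitz functions $\phi_l$ with $\sum_l\phi_l^2=1$ on the support of $\chi$, each supported within $\vep$ of a point $x_l$. If $\phi_l(n/X)\ne0$ and $|n-n'|\ll1/\rho$, then
$$\rho(n-n')=(x_l+O(\vep))\,T\log(n/n'),\qquad\phi_l(n'/X)=\phi_l(n/X)+o(1).$$
By uniform continuity and the boundedness of $\nu$, the weighted sum equals
$$\rho^{-2}\sum_l\chi(x_l)x_l^2\,\mathrm{Off}_{\psi(x_l\,\cdot)}\big(f(\phi_l)_X\big),$$
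up to an error whose upper limit tends to $0$ with $\vep$. The claim follows from Proposition~\ref{p:zero}.

\smallskip
\emph{Long intervals.} For $L\ge1$ let
$$\Lambda_L(u)=\frac1L\Big(1-\frac{|u|}L\Big)_+,\qquad S(x)=\frac1L\sum_{x<n\le x+L/\rho}f(n).$$
Opening the square and separating the diagonal, we find that
\begin{equation}\label{square}
\frac1X\int_0^XS(x)^2\,dx=V_X(\Lambda_L)+O(1/L)+o(1).
\end{equation}

We use the theorem of Matom\"aki and Radziwi\l{}\l{} \cite[Corollary 1.1]{MR2}. It applies to any real $1$-bounded multiplicative function on a multiplicative set such as $\cN$, and it gives the following. For each $\vep>0$, the proportion of $x\in[X,2X]$ with
$$\Big|S(x)-\frac1{X\rho}\sum_{X<n\le2X}f(n)\Big|>\vep$$
is $O(L^{-c})$ for some $c=c(\vep)>0$. Applying this on dyadic ranges, we see that $S$ tends to $c_f$ in measure on $[0,X]$, as first $X\to\infty$ and then $L\to\infty$.

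By Lemma~\ref{l:upper}, \eqref{gsum} and H\"older's inequality,
\begin{equation}\label{triples}
\big|\{n<n'<n''\text{ in }\cN\colon n\le X,\ n''-n\le Y\}\big|\ll X\rho^3Y^2.
\end{equation}
Together with the corresponding bounds for pairs and single points, this gives $\frac1X\int_0^X|S|^3\,dx\ll1$, uniformly in $L\ge1$. So $S$ tends to $c_f$ in mean square as well. By \eqref{square},
$$\lim_{L\to\infty}\limsup_{X\to\infty}|V_X(\Lambda_L)-c_f^2|=0.$$

\smallskip
\emph{General $\psi$.} If $\psi$ is continuous and compactly supported, then $\psi-(\int\psi)\Lambda_L$ has mean zero. The two preceding steps give \eqref{main}. A Riemann integrable $\psi$ can be approximated by a continuous function so that the error is dominated by a non-negative continuous function of small integral. Since $|f|\le\raz_\cN$, the contribution of the error is controlled by \eqref{main} for $\raz_\cN$. This completes the proof.\qed

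\section{Proofs of Theorem~\ref{th:squares} and the corollaries}\label{s:cor}

\begin{proof}[Proof of Theorem~\ref{th:squares}]
The pair $(\cB,\raz_\cB)$ is admissible with $\kappa=1/2$, and $\rho\Delta(X)\to1/c_\cB$. Apply Theorem~\ref{th:main} to the indicator functions of intervals slightly larger and slightly smaller than $[a/c_\cB,b/c_\cB]$. The number of pairs is $(c_\cB(b-a)+o(1))X\rho$, while $|\cB\cap[1,X]|\sim c_\cB X\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gaps}]
In (i), the mean is $L+o(1)$. The second moment is
$$\frac1X\sum_{n,n'\in\cB\cap[1,X]}(L\Delta(X)-|n-n'|)_++o(1).$$
The diagonal contributes $L+o(1)$. By Theorem~\ref{th:squares}, the other terms contribute $L^2+o(1)$.

For (ii), Theorem~\ref{th:squares} shows that there are $(L+o(1))|\cB\cap[1,X]|$ pairs in $\cB\cap[1,X]$ with $0<n'-n\le L\Delta(X)$. By \eqref{triples}, all but $O(L^2|\cB\cap[1,X]|)$ of them consist of consecutive elements.
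\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:fourier}]
Take $f=\lio\raz_\cN$, so that $c_f=0$. Open the square in $\frac1X\int_0^X|S_x(\xi)|^2\,dx$. The off-diagonal terms give $V_X(\psi)+o(1)$ with $\psi(u)=(L-|u|)_+e(\xi u)$, and this tends to $0$. The diagonal tends to $c_\cN L$.

In the same way, the derivative in $\xi$ satisfies
$$\frac1X\int_0^X|S_x'(\xi)|^2\,dx\to\frac{4\pi^2}3c_\cN L^3.$$
For fixed $L$, both averages are bounded uniformly in $\xi$ and $X$, by Lemma~\ref{l:nu}(i).

The rest is a variant of the second moment argument of \cite{KLRT}. Let $C_L$ be the $1/L$-neighbourhood of $C$. The Sobolev inequality on intervals of length $1/L$ gives
$$\sup_{\xi\in C}|S_x(\xi)|^2\ll\int_{C_L}\big(L|S_x(\xi)|^2+L^{-1}|S_x'(\xi)|^2\big)\,d\xi.$$
By dominated convergence, the average of the right-hand side over $x$ has upper limit $O(L^2\Leb(C_L))$ as $X\to\infty$. Since $C$ is compact, $\Leb(C_L)\to\Leb(C)$ as $L\to\infty$.
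\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} M.~V. Berry, M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London Ser. A 356 (1977), 375--394.
\bibitem{CK} R.~D. Connors, J.~P. Keating, \emph{Two-point spectral correlations for the square billiard}, J. Phys. A 30 (1997), 1817--1830.
\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005), 679--725.
\bibitem{FKR} T. Freiberg, P. Kurlberg, L. Rosenzweig, \emph{Poisson distribution for gaps between sums of two squares and level spacings for toral point scatterers}, Commun. Number Theory Phys. 11 (2017), 837--877.
\bibitem{FI} J. Friedlander, H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem{Ga} P.~X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika 23 (1976), 4--9.
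\bibitem{GT} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.
\bibitem{HR} H.~A. Helfgott, M. Radziwi\l{}\l{}, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem{Ho} C. Hooley, \emph{On the intervals between numbers that are sums of two squares. III}, J. Reine Angew. Math. 267 (1974), 207--218.
\bibitem{In} K.-H. Indlekofer, \emph{Scharfe untere Absch\"atzung f\"ur die Anzahlfunktion der $B$-Zwillinge}, Acta Arith. 26 (1974), 207--212.
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{KLRT} A. Kanigowski, M. Lema\'nczyk, F.~K. Richter, J. Ter\"av\"ainen, \emph{On the local Fourier uniformity problem for small sets}, arXiv:2310.05528.
\bibitem{Li} J.~D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.
\bibitem{MR1} K. Matom\"aki, M. Radziwi\l{}\l{}, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.
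\bibitem{MR2} K. Matom\"aki, M. Radziwi\l{}\l{}, \emph{Multiplicative functions in short intervals II}, arXiv:2007.04290.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l{}\l{}, T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020), 1--58.
\bibitem{Mo} H.~L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, Amer. Math. Soc., 1994.
\bibitem{OA} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026), github.com/openai/math.
\bibitem{Pi1} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.
\bibitem{Pi2} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.
\bibitem{RV} M. Rudelson, R. Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM 54 (2007), Art. 21.
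\bibitem{Sa} P. Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. 21 (1997), 181--203.
\bibitem{Ta1} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.
\bibitem{Ta2} T. Tao, \emph{Equivalence of the logarithmically averaged Chowla and Sarnak conjectures}, in: Number Theory -- Diophantine Problems, Uniform Distribution and Applications, Springer, 2017, 391--421.
\bibitem{Tr} J.~A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris 346 (2008), 1271--1274.
\bibitem{Sh} \emph{Two-point Chowla and multiplicative functions at shifted primes}, preprint (2026), arXiv:2612.15815.
\end{thebibliography}

\end{document}
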